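# Randomized k-server on ultrametrics is Θ(log k)-competitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an $O(\log k)$-competitive randomized algorithm for the $k$-server problem on every finite ultrametric, and hence on every hierarchically separated tree (HST). The ratio does not depend on the depth, the degrees or the number of leaves. This improves the $O(\log^2k)$ bound of Bubeck, Cohen, Lee, Lee and Mądry and matches the known lower bound. The algorithm averages minimizers of the work function under random prices. Its movement is paid for by the growth of a potential that never refers to the positions of the offline servers.

## 1. Introduction

In the $k$-server problem, $k$ servers occupy points of a metric space. Requests arrive online, and a server must move to each requested point. The cost is the total distance moved, and OPT denotes the offline optimum. The adversary is oblivious throughout.

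### Previous results

On general metrics, Bubeck, Coester and Rabani [BCR] refuted the conjectured randomized ratio $O(\log k)$ by constructing metrics that require $\Omega(\log^2k)$. They also proved an $\Omega(\log k)$ lower bound on every metric with more than $k$ points. A recent preprint [OAI] gives an $O(\log^2k)$ upper bound on all metrics.

These results leave the conjecture open on HSTs, the class on which most work on randomized $k$-server has been based. For HSTs the following was known.

- Bansal, Buchbinder, Mądry and Naor [BBMN] obtained a ratio polylogarithmic in $k$ and the number of points.
- Bubeck, Cohen, Lee, Lee and Mądry [BCLLM] obtained $O(\log^2k)$, and $O(D\log k)$ for depth $D$. The ratio $O(\log^2k)$ was later achieved by projections [BGMN] and in polynomial time [CC].
- The ratio $O(\log k)$ was known in special cases: uniform metrics [FKL+], weighted stars [BBN], HSTs of constant depth [BCLLM], and HSTs with $k+1$ leaves, through metrical task systems [BCLL].

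A 2014 preprint [Che] announces $O(\log k)$ for HSTs. The later literature does not treat that claim as established and records $O(\log^2k)$ as the best bound; see [CC]. We do not use it.

### The new result

**Theorem.** There is an absolute constant $C$ such that, for every $k\ge1$ and every finite ultrametric space, some randomized online $k$-server algorithm satisfies
$$\mathbb E[\mathrm{cost}]\le C\log(k+1)\cdot \mathrm{OPT}+c_0,$$
where $c_0$ does not depend on the request sequence.

By the lower bound of [BCR], the randomized competitive ratio is therefore $\Theta(\log k)$ on **every** finite ultrametric with more than $k$ points. We make no claim about running time.

### Method and credits

Our analysis resembles the two-step accounting of Ibrahimpur, Purohit, Svitkina, Vee and Wang [IPSVW] for caching with reserves. They pay for a fractional algorithm by the increase of a potential that does not mention the offline solution. They then compare with OPT by a separate dual argument.

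Our potential is the expected minimum of the work function plus random prices on subtrees. Bounded prices play the role of the dual solution: whatever their values, the potential is at most $O(\mathrm{OPT})$ plus a constant. We may therefore retune the price distribution online, provided that retuning never lowers the potential. We arrange that it always raises the potential, by enough to pay for the movement it causes.

Several other ingredients have precedents.

- Perturbed minimization is "follow the perturbed leader" [KV].
- Averaging minimizers of a linearly perturbed work function resembles the functional Steiner point [Sel] and the paging algorithm Equitable [ACN].
- Logarithmic rates that telescope along a path appear in [FM, BCLL, CL].
- Truncated exponential noise appears in [Bar], and special treatment of heavy children in [BBMN].
- Keeping server mass at internal nodes is used in [BCLLM].

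## 2. Preliminaries

Up to constant distortion, a finite ultrametric is the leaf metric of a tree of the following kind. All leaves have the same depth. The root is $o$, and $v^-$ denotes the parent of $v$. The nodes have weights with $w_v=w_{v^-}/16$, and the edge $vv^-$ has length $w_v$.

Fix such a tree, with node set $V$ and more than $k$ leaves. Write $a\preceq v$ if $a$ is $v$ or an ancestor of $v$, and put $P(v)=\{a\ne o:a\preceq v\}$.

A *configuration* is a set $S$ of $k$ leaves, and $n_v(S)$ is the number of its leaves in the subtree of $v$. At an additive constant cost, we may assume that the servers start at distinct leaves. The requests are $r_1,\dots,r_T$. We write "const" for quantities independent of the request sequence.

### The work function

Let $W_t(S)$ be the least cost of serving $r_1,\dots,r_t$ and ending in $S$. We use three facts from Koutsoupias and Papadimitriou [KP].

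**(W1)** We have $W_t\ge W_{t-1}\ge0$ and $\min_SW_T(S)=\mathrm{OPT}$. If $r_t\in S$, then $W_t(S)=W_{t-1}(S)$. Otherwise
$$W_t(S)=\min_{x\in S}\{W_{t-1}(S-x+r_t)+\mathrm{dist}(x,r_t)\}.$$

**(W2) Quasiconvexity.** For all configurations $S,S'$ and every $y\in S\setminus S'$, there is $x\in S'\setminus S$ with
$$W_t(S)+W_t(S')\ge W_t(S-y+x)+W_t(S'-x+y).$$

**(W3) Extended cost.** The numbers $e_t=\max_S(W_t(S)-W_{t-1}(S))$ satisfy $\sum_te_t\le 2k\cdot\mathrm{OPT}+\mathrm{const}$.

### Rounding

A *state* is a vector $y\in\mathbb R_{\ge0}^V$ with $y_o=k$ and $y_u\ge\sum_{v:v^-=u}y_v$ for all $u$. It describes a measure on the nodes that gives mass $y_v$ to the subtree of $v$. The transportation distance between two states is
$$\|y-y'\|=\sum_{v\ne o}w_v|y_v-y'_v|.$$

**Lemma 1.** Suppose a deterministic online algorithm produces states $y^0,y^1,\dots$ with $y^t_{r_t}=1$ and $\sum_t\|y^t-y^{t-1}\|\le\alpha\,\mathrm{OPT}+\mathrm{const}$. Then there is an $O(\alpha)$-competitive randomized algorithm.

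*Proof.* Maintain a measure $x$ on the leaves, starting at the initial configuration. At time $t$, take an optimal transport from $x$ to $y^t$ that leaves their common mass in place. Execute only the part that brings mass $1-x_{r_t}$ to $r_t$.

This lowers $\|x-y^t\|$ by the cost incurred. Hence the total movement of $x$ is at most that of $y$ plus a constant. Also, $x$ has total mass $k$, mass at most $1$ at each leaf, and mass $1$ at the request. So it is a fractional $k$-server algorithm.

By [BBMN, Theorem 7 of the arXiv version], on an HST with separation greater than $5$, every online fractional algorithm can be converted into a randomized one with a constant-factor loss. ∎

We also use Chebyshev's association inequality: if $f$ is nondecreasing and $g$ is nonincreasing in one real random variable, then $\mathbb E[fg]\le\mathbb E f\,\mathbb E g$.

## 3. The work function with prices

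Set
$$\Lambda=20\ln(8k),\qquad L=\lceil16\Lambda\rceil,\qquad \eta=(L+1)(3/4)^L .$$
Since $L+1\le e^\Lambda$, $k\le e^{\Lambda}$ and $(3/4)^L\le e^{-4\Lambda}$,
$$\eta\,k\,e^{2\Lambda}\le1.\tag{1}$$
Let $B$ be an absolute constant, fixed after Lemma 4, and let $K=B+5$.

For a price vector $p\in\mathbb R^V$, define
$$F_t(p)=\min_S\Big\{KW_t(S)+\sum_vw_vp_v\,n_v(S)\Big\}.$$
The price term equals $\sum_{x\in S}\xi_x$, where $\xi_x=\sum_{a\preceq x}w_ap_a$ is the total price of leaf $x$.

We smooth $F_t$. Let $\zeta\in[-1,1]^V$ have independent coordinates with density $\varphi(z)\propto(1-z^2)^L$. Writing $\partial_v=\partial/\partial p_v$, put
$$g_t(p)=\mathbb E\,F_t(p+\zeta),\qquad X^t_v(p)=\frac{\partial_vg_t(p)}{w_v},\qquad \Delta_t=g_t-g_{t-1}.$$

The function $g_t$ is $C^2$. The value $X_v^t(p)$ is the expectation of $n_v(S)$, where $S$ is the almost surely unique minimizer at $p+\zeta$. Thus $X_v^t\ge0$, $X_o^t=k$, and at each internal node $X^t$ is the sum of its values at the children. Symmetry of the Hessian gives
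$$w_j\,\partial_xX^t_j=w_x\,\partial_jX^t_x.\tag{2}$$

Call a $C^1$ function of $p$ **rooted at $v$** if it satisfies the following conditions:

- It depends only on $\xi$, and is unchanged when a constant is added to all $\xi_x$.
- It is nondecreasing in $\xi_x$ for leaves $x\succeq v$.
- It is nonincreasing in $\xi_x$ for all other leaves.

**Lemma 2.**

(a) The function $-X^t_v$ is rooted at $v$, and $|\partial_aX^t_v|\le2LX^t_v+\eta k$ for all $a$.

(b) Let $t\ge1$. On the box $\|p\|_\infty<K-1$ we have $X^t_{r_t}=1$. On this box $\Delta_t$ is nonnegative, agrees with a function rooted at $r_t$, and satisfies $|\partial_a\Delta_t|\le2L\Delta_t+\eta Ke_t$ for all $a$.

*Proof.* For almost every $\xi$, all configurations have different objective values. Fix such a $\xi$ and a leaf $y$. Let $S^+$ be the best configuration containing $y$, and $S^-$ the best one avoiding $y$.

Apply (W2) to $S^+,S^-,y$. The exchange preserves the total price, so uniqueness forces
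$$S^+=S^--x+y\quad\text{for some leaf }x.\tag{3}$$
As $\xi_y$ increases, $S^+$ and $S^-$ stay fixed, and the minimizer can switch only from $S^+$ to $S^-$. By (3), $n_v$ then weakly decreases if $y\succeq v$, and weakly increases otherwise. Averaging over $\zeta$ shows that $-X_v^t$ is rooted at $v$.

Let $r=r_t$. If $\|p\|_\infty<K$, then $|\xi_x-\xi_r|<K\,\mathrm{dist}(x,r)$ for every leaf $x\ne r$. By (W1), every minimizer for $F_t(p)$ therefore contains $r$. So $F_t(p)$ is the minimum of the time-$(t-1)$ objective over configurations containing $r$.

Consider this constrained minimum minus $F_{t-1}$, as a function of all $\xi$. It is continuous and piecewise linear. By (3), its gradient is almost everywhere $0$ or of the form $\mathbf 1_r-\mathbf 1_x$. Its smoothing is therefore rooted at $r$. Also, $0\le F_t-F_{t-1}\le Ke_t$.

For the derivative bounds, note that $|\varphi'|\le2L\varphi$ on $[-\frac12,\frac12]$. Since $\int_{-1}^1(1-z^2)^Ldz\ge2/(L+1)$, we also have
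$$\int_{|z|>1/2}|\varphi'|=2\varphi(\tfrac12)\le\eta.$$
Hence, if $h(p)=\mathbb EH(p+\zeta)$ with $0\le H\le M$, differentiating the kernel gives $|\partial_ah|\le2Lh+\eta M$. ∎

The next lemma bounds the whole gradient of a rooted function by one directional derivative.

**Lemma 3.** Let $h$ be rooted at $v$, and let $v'\preceq v$. Let $\omega_j\in[0,1]$ be node weights that do not increase from parent to child. Suppose numbers $d_j$, for $j\neq o$, satisfy:

1. $0\le d_j\le\omega_{j^-}$ for all $j\ne o$;
2. $d_a-d_b\ge\omega_{a^-}/4$ whenever $a\in P(v')$ and $b$ is a sibling of $a$.

Then at every point
$$\sum_{j\ne o}\omega_j|\partial_jh|\le12\sum_{j\ne o}d_j\,\partial_jh+R.$$
Here $R=0$ if $v'=v$. Otherwise $R=15\,w_{a^*}\,\partial_vh/w_v$, where $a^*$ is the child of $v'$ with $a^*\preceq v$.

*Proof.* The $\xi$-gradient of $h$ sums to zero, is nonnegative below $v$, and is nonpositive elsewhere. So it equals $\sum\pi_{xy}(\mathbf 1_x-\mathbf 1_y)$, summed over leaves $x\succeq v$ and $y\not\succeq v$, with $\pi_{xy}\ge0$ and $\sum\pi_{xy}=\partial_vh/w_v$. Thus
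$$\partial_jh=w_j\sum_{x,y}\pi_{xy}\big(\mathbf 1[j\preceq x]-\mathbf 1[j\preceq y]\big).$$

Fix a pair $(x,y)$ with lowest common ancestor $u$. Let $a\preceq x$ and $b\preceq y$ be the corresponding children of $u$; then $a\in P(v)$. Per unit of $\pi_{xy}$, the pair contributes at most $\frac{32}{15}w_a\omega_u$ to the left side.

If $a\in P(v')$, its contribution to $\sum d_j\partial_jh$ is at least $(\frac14-\frac1{15})w_a\omega_u=\frac{11}{60}w_a\omega_u$. This suffices because $12\cdot\frac{11}{60}\ge\frac{32}{15}$.

Otherwise $w_a\le w_{a^*}$, and that contribution is at least $-\frac{16}{15}w_{a^*}$. Such pairs are covered by $R$, because $\frac{32}{15}+12\cdot\frac{16}{15}<15$. ∎

## 4. The algorithm

### Parameters

Each node $v\ne o$ carries a number $q_v$, which estimates its share of its parent's server mass. Let $q_{\min}=1/(100|V|)$. Call $q$ *admissible* if every $q_v$ lies in $[q_{\min},1]$ and the values at the children of each node sum to at most $1.25$.

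Fix once and for all a $C^1$ function $c:\mathbb R\to[0,1]$ that is $0$ up to $0.65$ and $1$ from $0.75$ on. Put
$$\rho_v=1+\ln\frac1{q_v},\qquad\beta_v=\frac1{\rho_v},\qquad c_v=c(q_v),\qquad\ell_v=1-c_v .$$
We think of $c_v$ as heaviness and $\ell_v$ as lightness. For admissible $q$,
$$\text{each node has at most one child with }c_v>0.\tag{4}$$

Note that $q_v=e^{1-1/\beta_v}$ and $0<dq_v/d\beta_v\le2$. Define $\kappa(\beta)=\int_0^\beta e^{1-1/z}\,dz$. Then $\kappa'(\beta_v)=q_v$ and $\kappa(\beta_v)\le q_v$.

### Noise

Under the probability measure $\mu$, the variables $\tau\in[2,3]$, $s\in[0,1]$ and $U_v\in[0,1]$ for $v\ne o$ are independent and uniform. Let $\mu_1$ be $\mu$ with $\tau$ fixed to $3$, and let $\mu_2$ be $\mu$ with $s$ fixed to $0$. Put
$$\nu=(\mu+\mu_1+\mu_2)/3 .$$

Define
$$z_v=-\beta_v\ln\big(1-U_v+U_ve^{-\tau/\beta_v}\big),\qquad Y_v=1+\ln\frac1{1-U_v}.$$
Given $\tau$, the $z_v$ are independent, with densities
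$$f_v(z)=\frac{\rho_ve^{-\rho_vz}}{1-e^{-\rho_v\tau}}\quad\text{on }[0,\tau].$$
Since $\rho_v\ge1$ and $\tau\ge2$,
$$f_v(0)\le2\rho_v,\qquad f_v(\tau)\le 2\rho_ve^{-2\rho_v}\le q_v.\tag{5}$$
Direct calculation gives
$$f_v(z_v)=(1-U_v)f_v(0)+U_vf_v(\tau),\qquad\frac{\partial z_v}{\partial U_v}=\frac1{f_v(z_v)},\qquad\frac{\partial z_v}{\partial\tau}=\frac{U_vf_v(\tau)}{f_v(z_v)}.\tag{6}$$

### Weights

Fix a nonincreasing $C^1$ function $\theta$ that is $1$ on $[0,\Lambda]$ and $0$ on $[2\Lambda,\infty)$, with $|\theta'|\le2/\Lambda$. Define
$$\lambda_v=\sum_{a\in P(v)}\ell_a\rho_a,\qquad\gamma_a=1-\ell_ae^{-Lz_a},\qquad\Gamma_v=\prod_{a\in P(v)}\gamma_a,$$
$$\chi_v=\theta(\lambda_v)\,\Gamma_v,\qquad\psi_v=\frac{\chi_v}{\mathbb E[\Gamma_v\mid\tau]}.$$
The weights $\chi_v$ lie in $[0,1]$ and do not increase from parent to child. We will use
$$\frac{\partial\gamma_a}{\partial z_a}=L(1-\gamma_a),\qquad\sum_{a\in P(v)}\Gamma_{a^-}(1-\gamma_a)=1-\Gamma_v\le1.\tag{7}$$

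### Prices, potential and state

The random price of $v$ is
$$p_v=\ell_vz_v+c_v\Big(\frac\tau2+\frac{s\,\chi_{v^-}}{4L}\Big)+B\beta_v-\frac B{16}\sum_{b:\,b^-=v}\kappa(\beta_b).\tag{8}$$
For the root, only the last term is present. If $q$ is admissible, then $\|p\|_\infty\le B+3<K-1$, so Lemma 2(b) applies.

Evaluating at these random prices, define the deterministic quantities
$$G=\mathbb E_\nu\,g_t(p),\qquad m_v=\mathbb E_\nu X^t_v(p),\qquad y_v=\mathbb E_\mu[\psi_vX^t_v(p)].$$
They depend on $t$ and $q$. Here $G$ is the potential, the masses $m_v$ guide the choice of $q$, and $y$ is the algorithm's state. We drop the superscript $t$ when it is clear.

The masses are additive over children and $m_o=k$. In particular,
$$\sum_{x\succeq v}w_xm_x\le2w_vm_v.\tag{9}$$

The parts of (8) have the following purposes.

- The noise $z_v$ has rate about $\ln(m_{v^-}/m_v)$. These rates telescope along a path, which gives the single logarithm.
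- A path may contain arbitrarily many heavy nodes, so they share the one variable $\tau$. Truncating every $z_v$ at this same $\tau$ merges the upper boundary terms of an integration by parts into one term.
- The weights $\chi_v$ and the variable $s$ deal with the lower boundary $z_v=0$.
- The two terms containing $B$ make $G$ increase when $q_v$ moves toward $m_v/m_{v^-}$.

### Tuning

Call a node $v$ *active* if $m_v\ge1/8$. A node $v\ne o$ with parent $u$ is

- *demotable* if $u$ is active, $q_v\ge2q_{\min}$ and $q_vm_u\ge1.2\,m_v$;
- *promotable* if $v$ is active and $q_vm_u\le0.8\,m_v$.

For fixed $t$, the masses are continuous in $q$ on the compact cube $[q_{\min},1]^{V\setminus\{o\}}$. Choose $\delta_t\in(0,q_{\min}]$ so small that changing one coordinate by at most $\delta_t$ changes every $m_v$ and every $q_vm_{v^-}$ by at most $q_{\min}/200$.

To **tune**, repeat the following, with ties broken in a fixed order.

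1. If some $v$ is demotable, decrease $q_v$ by $\delta_t$.
2. Otherwise, if some $v$ is promotable, increase $q_v$ by $\delta_t$.
3. Otherwise, stop.

**The algorithm.** Start with all $q_v=q_{\min}$ and tune at time $0$. When $r_t$ arrives, first replace $g_{t-1}$ by $g_t$, keeping $q$ fixed. We call this the *request step*. Then tune, and output the resulting $y$ as $y^t$.

## 5. Tuning raises the potential

**Lemma 4.** Let $q$ be admissible and let $v\ne o$ have parent $u$. A prime denotes $\partial/\partial\beta_v$, with $\tau,s,U$ fixed. The implied constants below are absolute and do not depend on $B$ or $K$.

(a) $\psi_x\le2\chi_x$ for all $x$.

(b) $X_v$ is nonincreasing in $U_v$, and $\mathbb E_\nu[Y_vX_v]\le2m_v$.

(c) $\chi_x'$ and $\psi_x'$ are $O(L)$. They vanish unless $x\succeq v$ and $\lambda_x\le2\Lambda$.

(d) $p_u'=-Bq_v/16$ and $p_v'=B+O(Y_v)$. There is a deterministic set $J$ of strict descendants of $v$, with $\sum_{x\in J}w_x\le e^{2\Lambda}w_v$, such that $p_x'=O(1)$ for $x\in J$. All other $p_x'$ vanish.

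(e) $|G'-Bw_v(m_v-q_vm_u)|\le C_1w_vm_v$ for an absolute constant $C_1$.

*Proof.* (a) By (5), $\mathbb E[1-\gamma_a\mid\tau]\le\ell_af_a(0)/L\le2\ell_a\rho_a/L$. If $\lambda_x\le2\Lambda$, it follows that
$$\mathbb E[\Gamma_x\mid\tau]\ge1-2\lambda_x/L\ge\tfrac12.\tag{10}$$
Otherwise $\chi_x=\psi_x=0$.

(b) Raising $U_v$ weakly raises the prices $p_x$ with $x\succeq v$ and changes no other price. By Lemma 2(a), $X_v$ does not increase. Now apply Chebyshev's inequality in $U_v$, using $\mathbb EY_v=2$.

(c) The function $z_v$ is homogeneous of degree one in $(\beta_v,\tau)$, so $\beta_vz_v'=z_v-\tau\,\partial z_v/\partial\tau$. As a function of $\tau\geq0$, it is concave, nondecreasing and zero at $0$. Therefore
$$0\le z_v'\le\rho_vz_v\le Y_v.\tag{11}$$

The vanishing claim follows from the definitions. Suppose $x\succeq v$ and $\lambda_x\le2\Lambda$. Then $\rho_v\le2\Lambda$, because either $\ell_v=1$ or $q_v>0.65$.

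Since $\ell_v'=O(1)$, we get $\lambda_x'=O(\rho_v^2)$, and hence $(\theta(\lambda_x))'=O(\Lambda)$. By (11),
$$|\gamma_v'|\le O(1)+\rho_v\,Lz_ve^{-Lz_v}=O(L).$$
So $\chi_x'$ and $(\mathbb E[\Gamma_x\mid\tau])'$ are $O(L)$. By (10), so is $\psi_x'$.

(d) The formulas for $p_u'$ and $p_v'$ follow from (8) and (11). Any other price depends on $\beta_v$ only through $\chi_{x^-}$. Take
$$J=\{x\succ v:\ c_x>0,\ \lambda_{x^-}\le2\Lambda\}.$$
By (c), $p_x'=O(1)$ on $J$, and the remaining derivatives vanish.

By (4), the children $b$ of any node satisfy $\sum_be^{-\ell_b\rho_b}\le1+1.25/e\le2$. Hence at most $2^ie^{2\Lambda}$ nodes lying $i$ levels below $v$ have $\lambda\le2\Lambda$. Each has at most one child in $J$. Thus
$$\sum_{x\in J}w_x\le e^{2\Lambda}w_v\sum_{i\ge0}2^i16^{-i-1}\le e^{2\Lambda}w_v.$$

(e) We have $G'=\sum_xw_x\mathbb E_\nu[X_xp_x']$. Apply (d), (b), (9) and $w_u=16w_v$. ∎

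**Fix $B=21(C_1+1)$.** From now on, implied constants may depend on the absolute constants $B$ and $K$.

**Lemma 5.** Tuning keeps $q$ admissible and terminates. View a step at a node $v$ with parent $u$ as a continuous change of $\beta_v$. Throughout the step,
$$dG\ge w_v(m_v+q_vm_u)\,|d\beta_v|.\tag{12}$$
Throughout a promotion, $m_v\ge1/10$.

*Proof.* The initial $q$ is admissible, and demotions preserve admissibility. When a promotion starts, $u$ is active and none of its children is demotable. Each child $b$ then has
$$q_b\le2q_{\min}+1.2\,m_b/m_u.\tag{13}$$
These values sum to at most $1.22$, and $q_v\le0.8$. Adding $\delta_t\le0.01$ preserves admissibility.

At the start of a promotion, $m_v\ge1/8$ and $0.9m_v-q_vm_u\ge1/80$. By the choice of $\delta_t$, we have $m_v\ge1/10$ and $q_vm_u\le0.9m_v$ throughout the step.

At the start of a demotion, $q_vm_u\ge q_{\min}/4$ and $q_vm_u-1.1m_v\ge q_{\min}/48$. So $q_vm_u\ge q_{\min}/5$ and $q_vm_u\ge1.1m_v$ throughout the step.

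In both cases, $m_v-q_vm_u$ has the sign of $d\beta_v$ and absolute value at least $(m_v+q_vm_u)/21$. Lemma 4(e) now gives (12).

Each step changes $\beta_v$ by at least $\delta_t/2$, so it raises $G$ by at least $w_vq_{\min}\delta_t/10$. For fixed $t$, $G$ is bounded on the cube. Hence tuning terminates. ∎

Let $\mathrm{Sib}(v)$ be the set of siblings of nodes in $P(v)$.

**Lemma 6.** When tuning stops, every active node $v$ satisfies
$$\lambda_v\le\sum_{a\in P(v):\,\ell_a>0}\rho_a\le\Lambda\qquad\text{and}\qquad\sum_{b\in\mathrm{Sib}(v)}q_b\le\Lambda.$$

*Proof.* All ancestors of $v$ are active. For $a\in P(v)$, put $R_a=m_{a^-}/m_a\ge1$. Then
$$\sum_{a\in P(v)}\ln R_a=\ln(k/m_v)\le\ln(8k).$$

Since $a$ is not promotable, $q_a>0.8/R_a$. If $\ell_a>0$, then $q_a<0.75$, and so $R_a>16/15$. In that case
$$\rho_a\le1+\ln1.25+\ln R_a\le20\ln R_a.$$
Summing proves the first claim.

No node is demotable, so (13) applies at each level of the path. It gives
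$$\sum_{b\in\mathrm{Sib}(v)}q_b\le0.02+1.2\sum_{a\in P(v)}(1-1/R_a)\le0.02+1.2\ln(8k)\le\Lambda.\qquad∎$$

**Lemma 7.** Each output $y^t$ is a state, and $y^t_{r_t}=1$ for $t\ge1$.

*Proof.* Clearly $y\ge0$ and $y_o=k$. Let $b$ be a child of $u$. Conditional independence given $\tau$, together with monotonicity of $\theta$, gives
$$\psi_b\le\psi_u\,\frac{\gamma_b}{\mathbb E[\gamma_b\mid\tau]}.$$
As functions of $U_b$, the factor $\psi_u$ is constant, $\gamma_b$ is nondecreasing and $X_b$ is nonincreasing. Chebyshev's inequality gives $y_b\le\mathbb E_\mu[\psi_uX_b]$. Summing over the children gives $\sum_by_b\le y_u$.

By Lemma 2(b), $X_{r_t}=1$ for every value of the noise. So $r_t$ is active, and $\theta(\lambda_{r_t})=1$ by Lemma 6. Hence $y_{r_t}=\mathbb E_\mu\psi_{r_t}=1$. ∎

## 6. The cost of a request step

The request step at time $t$ raises $G$ by $\mathbb E_\nu\Delta_t\ge0$.

**Lemma 8.** The request step moves $y$ by $O(L\,\mathbb E_\nu\Delta_t+\eta e_t)$.

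*Proof.* Write $\Delta=\Delta_t$ and $r=r_t$. The weights $\psi_j\le2$ do not change during the step. So the movement is at most
$$2\,\mathbb E_\mu\sum_{j\ne o}|\partial_j\Delta|.$$

Let $v'$ be the deepest node on the path from $o$ to $r$ that is active just before the step. Lemma 6 applies to $v'$. Put $A=\{a\in P(v'):\ell_a>0\}$. In the coordinates $(\tau,s,U)$, consider the vector field
$$D=\frac{\partial}{\partial\tau}+\sum_{a\in A}f_a(0)(1-U_a)\frac{\partial}{\partial U_a}-\sum_{b\in\mathrm{Sib}(v')}f_b(\tau)\,U_b\frac{\partial}{\partial U_b}.$$

*Effect on prices.* By (6), $Dz_a=1$ for $a\in A$, $Dz_b=0$ for $b\in\mathrm{Sib}(v')$, and $Dz_j\in[0,1]$ for every $j$. By (7),
$$0\le D\chi_j\le L\sum_{a\in P(j)}(1-\gamma_a)\prod_{a'\in P(j)\setminus\{a\}}\gamma_{a'}\le L.$$
Consequently
$$d_j:=Dp_j=\ell_j\,Dz_j+c_j\vartheta_j\qquad\text{for some }\vartheta_j\in[\tfrac12,\tfrac34].$$
In particular $0\le d_j\le1$.

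Let $a\in P(v')$ and let $b$ be a sibling of $a$. If $c_a=0$, then $d_a=1$ and $d_b\le\frac34$. If $c_a>0$, then $d_a\ge\frac12$, and $d_b=0$ by (4).

So Lemma 3 applies with $\omega\equiv1$. Since $\partial_r\Delta/w_r\le1$, it gives
$$\sum_{j\ne o}|\partial_j\Delta|\le12\,D\Delta+15\,w_{a^*}.\tag{14}$$
Here $a^*$ is the child of $v'$ toward $r$. The last term is absent if $v'=r$.

*The first term.* For any $C^1$ function $H\ge0$ on $[0,1]$,
$$\int_0^1(1-U)H'\,dU=\int_0^1H-H(0)\le\int_0^1H,\qquad-\int_0^1UH'\,dU=\int_0^1H-H(1)\le\int_0^1H.$$
Also, $\mathbb E_\mu[\partial\Delta/\partial\tau]\le\mathbb E_{\mu_1}\Delta$, because $\Delta\geq 0$ at $\tau=2$. By (5) and Lemma 6,
$$\mathbb E_\mu[D\Delta]\le\mathbb E_{\mu_1}\Delta+\Big(\sum_{a\in A}2\rho_a+\sum_{b\in\mathrm{Sib}(v')}q_b\Big)\mathbb E_\mu\Delta\le\mathbb E_{\mu_1}\Delta+3\Lambda\,\mathbb E_\mu\Delta.$$
This is $O(L)\,\mathbb E_\nu\Delta$.

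*The last term.* The node $a^*$ was inactive, so $\mathbb E_\mu X^{t-1}_{a^*}\le3m_{a^*}<3/8$. After the step, $X^t_{a^*}\ge1$. By Lemma 2(b),
$$\tfrac58\,w_{a^*}\le\mathbb E_\mu[\partial_{a^*}\Delta]\le2L\,\mathbb E_\mu\Delta+\eta Ke_t .$$

Taking expectations in (14) completes the proof. ∎

## 7. The cost of tuning

A price change at one node can move server mass across edges far above it. The next lemma bounds this effect, regardless of the node's depth.

**Lemma 9.** For admissible $q$ and every $v\ne o$,
$$\mathbb E_\mu\Big[Y_v\sum_{j\ne o}\chi_j|\partial_jX_v|\Big]=O(Lm_v+\eta k).$$

*Proof.* Let $A=P(v)\setminus\{v\}$. Condition on $\tau$ and on all $U_x$ with $x\notin A$. This fixes $Y_v$. The remaining independent coordinates are $s$ and $(z_a)_{a\in A}$. Consider the vector field
$$D=2L\frac{\partial}{\partial s}+\sum_{a\in A}\alpha_a\frac{\partial}{\partial z_a},\qquad\alpha_a=\chi_{a^-}\ell_a(1-e^{-Lz_a}).$$

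*Effect on prices.* We have $0\le\alpha_a\le\Gamma_{a^-}\gamma_a$. By (7),
$$0\le D\chi_j\le L\chi_j\sum_{a\in A\cap P(j)}\Gamma_{a^-}(1-\gamma_a)\le L\chi_j.$$
Therefore
$$Dp_j=\mathbf 1[j\in A]\,\ell_j\alpha_j+c_j\vartheta_j\chi_{j^-}\qquad\text{for some }\vartheta_j\in[\tfrac12,\tfrac34].$$

Define corrections $\varepsilon_a=\chi_{a^-}\ell_a^2e^{-Lz_a}$ for $a\in A$, $\varepsilon_v=\chi_{v^-}\ell_v^2$, and $\varepsilon_j=0$ otherwise. By (7), $\sum_j\varepsilon_j\le2$. Put
$$d_j=Dp_j+\varepsilon_j=\chi_{j^-}\big(\mathbf 1[j\in P(v)]\,\ell_j^2+c_j\vartheta_j\big).$$
Then $0\le d_j\le\chi_{j^-}$.

Let $a\in P(v)$ and let $b$ be a sibling of $a$. If $c_a=0$, then $d_a-d_b\ge\chi_{a^-}/4$. If $c_a>0$, then $d_b=0$ by (4), and
$$d_a\ge\chi_{a^-}\big((1-c_a)^2+c_a/2\big)\ge\tfrac7{16}\chi_{a^-}.$$

Apply Lemma 3 with $h=-X_v$, $v'=v$ and $\omega=\chi$. Bounding the correction terms by Lemma 2(a), we get
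$$\sum_{j\ne o}\chi_j|\partial_jX_v|\le-12\,DX_v+24\,(2LX_v+\eta k).\tag{15}$$

*Integration by parts.* The coefficient $\alpha_a$ vanishes at $z_a=0$, the density $f_a$ is decreasing, and $X_v\ge0$. Hence
$$-\int_0^\tau\alpha_a\frac{\partial X_v}{\partial z_a}f_a\,dz_a\le\int_0^\tau\frac{\partial\alpha_a}{\partial z_a}X_vf_a\,dz_a.$$
By (7),
$$\sum_{a\in A}\frac{\partial\alpha_a}{\partial z_a}=L\sum_{a\in A}\chi_{a^-}(1-\gamma_a)\le L.$$
Also, $-\int_0^1(\partial X_v/\partial s)\,ds\le X_v|_{s=0}$.

Multiply by $Y_v$ and remove the conditioning. By Lemma 4(b),
$$\mathbb E_\mu[-Y_v\,DX_v]\le2L\,\mathbb E_{\mu_2}[Y_vX_v]+L\,\mathbb E_\mu[Y_vX_v]=O(Lm_v).$$
Combining this with (15), Lemma 4(b) and $\mathbb EY_v=2$ proves the lemma. ∎

**Lemma 10.** Let $Q$ be the total increase of $G$ over all tuning steps. These steps move $y$ by $O(LQ)$ in total.

*Proof.* Consider a step at $v$ with parent $u$, and let a prime denote $\partial/\partial\beta_v$. Then
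$$y_j'=\mathbb E_\mu[\psi_j'X_j]+\sum_x\mathbb E_\mu[\psi_j\,p_x'\,\partial_xX_j].$$
By (2) and Lemma 4(a),(c),
$$\sum_{j\ne o}w_j|y_j'|\le O(L)\sum_{j\succeq v}w_jm_j+2\sum_xw_x\,\mathbb E_\mu\Big[|p_x'|\sum_{j\ne o}\chi_j|\partial_jX_x|\Big].$$

The term $x=o$ vanishes, since $X_o$ is constant. For the other terms, use Lemma 4(d), the bound $Y_x\ge1$, and Lemma 9. The second sum is then
$$O\Big(q_vw_u(Lm_u+\eta k)+\sum_{x\in J\cup\{v\}}w_x(Lm_x+\eta k)\Big).$$
By (9), (1) and the bound on the weight of $J$,
$$\sum_{j\ne o}w_j|y_j'|=O\big(L\,w_v(m_v+q_vm_u)+w_v\big).$$

Integrate this over all tuning steps. By (12), the first term contributes $O(LQ)$.

The second term contributes $O\big(\sum_vw_v\int|d\beta_v|\big)$. Every $\beta_v$ starts at its least possible value, so its total decrease is at most its total increase. During a promotion, Lemma 5 gives $w_v\,d\beta_v\le10\,dG$. Hence $\sum_vw_v\int|d\beta_v|\le20Q$. ∎

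## 8. Proof of the theorem

Every request step and every tuning step weakly increases $G$. By Lemmas 8 and 10,
$$\sum_t\|y^t-y^{t-1}\|\le O(L)\,(G_{\rm final}-G_{\rm initial})+O(\eta)\sum_te_t .$$

All prices, including the smoothing noise, have absolute value at most $K$. So the price of any configuration has absolute value at most $2Kkw_o$. It follows that
$$G_{\rm final}\le K\cdot\mathrm{OPT}+2Kkw_o,\qquad G_{\rm initial}\ge-2Kkw_o.$$

By (W3) and (1), $\eta\sum_te_t\le2\,\mathrm{OPT}+\mathrm{const}$. Since $K$ is absolute and $L=O(\log(k+1))$,
$$\sum_t\|y^t-y^{t-1}\|\le O(\log(k+1))\cdot\mathrm{OPT}+\mathrm{const}.$$

The states are determined online and deterministically, and they serve the requests by Lemma 7. Lemma 1 converts them into the required randomized algorithm. ∎
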